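\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec,hyperref}
\titleformat{\subsection}{\it}{\thesubsection.\enspace}{1pt}{}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\trho}{\widetilde{\rho}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Large time behavior of finite energy weak solutions to the compressible Euler equations with damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\hrule

\begin{abstract}
We determine the large time behavior of the isentropic or isothermal Euler equations with damping in $\R^d$, $d\geq1$, around a constant positive density. The solutions may be arbitrarily large, discontinuous and unbounded, and they may contain vacuum. The energy of every admissible weak solution tends to zero. For $0<\sigma\leq\frac d2+2$ it is $O(t^{-\sigma})$ if and only if an explicit combination of the initial data belongs to $\dot B^{-\sigma}_{2,\infty}$. For integrable data we obtain the optimal rates $t^{-\frac d2}$ for the energy and $t^{-\frac d2-1}$ for the kinetic energy, the convergence to a diffusion wave, and Darcy's law. The same results hold for dissipative solutions with an exponentially small defect, which we construct for all data of finite energy. The proof rests on a Fourier splitting estimate in which the usual high frequency cross term is replaced by a space-time optimal transport map.

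\vspace*{5pt}
\noindent{\it 2020 Mathematics Subject Classification}: 35Q31, 35B40, 35L65, 76N15, 49Q22.

\vspace*{5pt}
\noindent{\it Keywords}: Euler equations with damping; weak solutions; Fourier splitting; time decay rate; Darcy's law.
\end{abstract}

\vspace*{10pt}
\tableofcontents

\section{Introduction}

The flow of a gas through a porous medium filling $\R^d$, $d\geq1$, is described by the Euler equations with damping:
\begin{align}\label{eq}
\left\{
\begin{array}{l}
\rho_t+\dv m=0,\\[1ex]
m_t+\dv\Big(\dfrac{m\otimes m}{\rho}\Big)+\nabla p(\rho)=-m,\\[2ex]
(\rho,m)|_{t=0}=(\rho_0,m_0),\qquad (\rho,m)\to(1,0)\ \text{ as }|x|\to\infty.
\end{array}
\right.
\end{align}
Here $\rho\geq0$ is the density, $m$ is the momentum, and $p(\rho)=\rho^\gamma$ with $\gamma\geq1$ is the pressure. The friction coefficient, the constant in the pressure law and the positive density at infinity have been made equal to $1$ by scaling.

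Let $H(\rho)=\frac{\rho^\gamma}{\gamma-1}$ if $\gamma>1$, and $H(\rho)=\rho\ln\rho$ if $\gamma=1$. We set
$$G(\rho|r)=H(\rho)-H(r)-H'(r)(\rho-r),\qquad G(\rho)=G(\rho|1),$$
and
$$K(t)=\int_{\R^d}\frac{|m|^2}{\rho}\,dx,\qquad E(t)=\frac12K(t)+\int_{\R^d}G(\rho)\,dx.$$
Where $\rho=0$, the quotient $|m|^2/\rho$ is $0$ if $m=0$ and $+\infty$ otherwise. Smooth solutions satisfy $E'+K=0$, so friction acts only on the kinetic part of the energy.

One expects that inertia becomes negligible for large times. The momentum should then obey Darcy's law $m=-\nabla p(\rho)$, and $\rho-1$ should behave like a solution of the heat equation $\theta_t=\gamma\Delta\theta$. Large smooth solutions can break down in finite time \cite{STW}, so for general data this is a question about weak solutions.

\subsection{Short reviews for the one-dimensional problem}

For small smooth solutions, L. Hsiao and T.-P. Liu \cite{HL} proved the convergence to a diffusion wave. The rates were sharpened by K. Nishihara \cite{Ni} and by K. Nishihara, W. Wang and T. Yang \cite{NWY}. Bounded entropy solutions were constructed by X. Ding, G.-Q. Chen and P. Luo \cite{DCL}, and $BV$ solutions were studied by C. Dafermos and R. Pan \cite{DP}. Convergence rates for entropy solutions were obtained by C. Zhu \cite{Zhu} and, for large bounded solutions with vacuum and possibly different end states, by F. Huang and R. Pan \cite{HP}. For bounded solutions of finite mass the limit is the Barenblatt profile, see \cite{HMP,HPW}. These results on weak solutions use an $L^\infty$ bound and the one-dimensional structure.

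\subsection{Short reviews for the multi-dimensional problem}

For $d\geq2$ the theory of small regular solutions is well developed. W. Wang and T. Yang \cite{WY} proved pointwise estimates. T. Sideris, B. Thomases and D. Wang \cite{STW} and Z. Tan and G. Wu \cite{TW} obtained $L^2$ decay rates in $\R^3$. General partially dissipative systems were treated by S. Bianchini, B. Hanouzet and R. Natalini \cite{BHN}, and in Besov spaces by J. Xu and S. Kawashima \cite{XK} and by T. Crin-Barat and R. Danchin \cite{CD}. Recent extensions, still for regular solutions near equilibrium, are \cite{CSZ,ZSL}.

Much less is known about weak solutions. C. Lattanzio and A. Tzavaras \cite{LT} justified the large friction limit on finite time intervals by relative entropy. The closest work is that of T. Eiter and S. Schindler \cite{ES}, who proved convergence to a self-similar profile in parabolic scaling variables. That change of variables multiplies the energy by $t^{-d/2}$, so convergence in those variables does not by itself imply that $E(t)$ decays. For viscous fluids in bounded domains, the exponential decay of weak and dissipative solutions is studied in \cite{NN}. We know of no result for \eqref{eq} with $d\geq2$ showing that the energy of a general weak solution tends to zero, with or without a rate.

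\subsection{Main results}

We settle this problem in every dimension, without any smallness, regularity or boundedness assumption.

The starting point is an idea of W. Deng, W. Luo and Z. Yin \cite{DLY}, who studied small strong solutions of a compressible polymeric model. They observed that in Schonbek's Fourier splitting method \cite{Sc} the dissipation of the density is needed only outside a ball $\{|\xi|^2\lesssim (1+t)^{-1}\}$. It can therefore be produced by a cross term that is restricted to this time dependent region and carries a small time weight. They also improved a weak initial decay to the optimal one by a bootstrap in Besov spaces of negative index.

For \eqref{eq} the natural cross term is $\langle m,\nabla\Delta^{-1}\rho^{high}\rangle$. Its time derivative contains
$$\int\frac{m\otimes m}{\rho}:\nabla^2\Delta^{-1}\rho^{high}\,dx\qquad\text{and}\qquad\int p(\rho)\rho^{high}\,dx,$$
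and neither integral is defined when only the energy is finite. Our proof has three steps.

\smallskip\noindent
{\bf Step 1}. We replace $\nabla\Delta^{-1}\rho^{high}$ by the displacement of a Brenier map in space-time. This map transports the pressure, divided by its spatial averages at a scale $\ell$, to the Lebesgue measure. The displacement has size $\ell$ in a quadratic mean, and its gradient is bounded from below. The lower bound suffices because the mass-momentum tensor is nonnegative.

\noindent
{\bf Step 2}. We take $\ell$ to be a small multiple of $\sqrt t$. This gives a Fourier splitting inequality for the energy, and a bootstrap gives the sharp rates.

\noindent
{\bf Step 3}. We apply the same estimate with $\ell=1$ around the diffusion wave. This gains one more power of $t$ and leads to Darcy's law.

\smallskip
Testing a nonnegative tensor with a Brenier map and using the arithmetic-geometric mean inequality is D. Serre's method of compensated integrability \cite{Se}. What is new in Step 1 is a localized form of it which is accurate to second order near a constant state and sees only the scales below $\ell$. The comparison with the linear solution follows M. Wiegner \cite{Wi}. For characterizations of decay by Besov norms, see L. Brandolese \cite{Bra}.

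We use the notion of solution of D. Breit, E. Feireisl and M. Hofmanov\'a \cite{BFH}, adapted to \eqref{eq}. It includes the usual weak solutions.

\begin{defi}\label{def}
Let $E(0)<\infty$. A dissipative solution of \eqref{eq} consists of $(\rho,m,R,\cE)$ with the following properties.

{\rm(a)} The pair $(\rho,m)$ is weakly continuous from $[0,\infty)$ to $L^1_{loc}(\R^d)$, takes the value $(\rho_0,m_0)$ at $t=0$, and $\rho\geq0$. The stress $R$ is a weakly-$*$ measurable function of $t$ whose values are finite measures of nonnegative symmetric matrices. In the sense of distributions,
\begin{align}\label{ER}
\rho_t+\dv m=0,\qquad m_t+\dv\Big(\frac{m\otimes m}{\rho}+R\Big)+\nabla p(\rho)=-m.
\end{align}

{\rm(b)} The total energy $\cE$ is right continuous, $\cE(0)=E(0)$, $E(t)\leq\cE(t)$ for all $t$, and
\begin{align}\label{EI}
\cE(t)+\int_s^tK(t')\,dt'\leq\cE(s)\qquad\text{for all }0\leq s\leq t.
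\end{align}

{\rm(c)} The defect $\fd=\cE-E$ satisfies $\int_{\R^d}\tr R(t)\leq\max\{2,d(\gamma-1)\}\,\fd(t)$ for a.e. $t$.

\smallskip\noindent
If $\fd=0$ a.e., then $R=0$ and we call $(\rho,m)$ an admissible weak solution.
\end{defi}

Thus an admissible weak solution is a distributional solution of \eqref{eq} that satisfies the energy inequality from time $0$ and from almost every later time. Bounded entropy solutions of finite energy are examples. Our only hypothesis is that, for some $\kappa\geq0$,
\begin{align}\label{hyp}
\fd(t)\leq\kappa e^{-t}\qquad\text{for a.e. }t>0.
\end{align}
Every admissible weak solution satisfies \eqref{hyp} with $\kappa=0$.

Put $n=\rho-1$, $n_0=\rho_0-1$ and $r_0=\frac1{4\sqrt\gamma}$. For $|\xi|\leq r_0$ let $\lambda_\pm=\frac12\big(-1\pm\sqrt{1-4\gamma|\xi|^2}\big)$. The effective datum $b\in L^2(\R^d)$ is defined by
\begin{align}\label{b}
\widehat b(\xi)=\mathbf 1_{\{|\xi|\leq r_0\}}\,\frac{-\lambda_-\widehat{n_0}(\xi)-i\xi\cdot\widehat{m_0}(\xi)}{\lambda_+-\lambda_-}.
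\end{align}
To leading order, $b$ is the low frequency part of $n_0-\dv m_0$. We write $S_r$ for the Fourier projection onto $\{|\xi|\leq r\}$.

\begin{theo}\label{th1}
Let $d\geq1$, $\gamma\geq1$ and $E(0)<\infty$. Let $(\rho,m)$ be an admissible weak solution of \eqref{eq}, or more generally a dissipative solution satisfying \eqref{hyp}.

{\rm(1)} $E(t)\to0$ as $t\to\infty$.

{\rm(2)} Let $0<\sigma\leq\frac d2+2$. There is a constant $C$ such that
\begin{align}\label{rate}
E(t)\leq C(1+t)^{-\sigma}\qquad\text{for all }t\geq0
\end{align}
if and only if $b\in\dot B^{-\sigma}_{2,\infty}$. In that case $C$ depends only on $d,\gamma,\sigma,\kappa,E(0)$ and $\|b\|_{\dot B^{-\sigma}_{2,\infty}}$.

{\rm(3)} If $0<\sigma<\frac d2+2$, $b\in\dot B^{-\sigma}_{2,\infty}$ and $\liminf_{r\to0}r^{-\sigma}\|S_rb\|_{L^2}>0$, then $E(t)\geq c\,t^{-\sigma}$ for some $c>0$ and all large $t$.
\end{theo}

\begin{theo}\label{th2}
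In the setting of Theorem \ref{th1}, assume that $b\in\dot B^{-\frac d2}_{2,\infty}$, which holds if $\rho_0-1,\,m_0\in L^1(\R^d)$. Let $\theta(t)=e^{\gamma t\Delta}b$. Then for all large $t$,
\begin{align}\label{wave}
\int_{\R^d}\Big(\frac{|m|^2}{\rho}+G(\rho\,|\,1+\theta)\Big)(t,x)\,dx\leq Ct^{-\frac d2-1},
\end{align}
and Darcy's law holds in the form
\begin{align}\label{darcy}
\frac1t\int_t^{2t}\!\!\int_{\R^d}\frac{|m+\gamma\rho\nabla\theta|^2}{\rho}\,dxds\leq Ct^{-\frac d2-\frac32}.
\end{align}
\end{theo}

The next result shows that these theorems apply to all initial data of finite energy.

\begin{theo}\label{th3}
Let $d\geq1$, $\gamma\geq1$, $E(0)<\infty$ and $\kappa>0$. Then \eqref{eq} has a dissipative solution satisfying \eqref{hyp}.
\end{theo}

\begin{rema}
Let $\rho_0-1,\,m_0\in L^1$ and $M=\int(\rho_0-1)\,dx\neq0$. Then $\widehat b$ is bounded, it is continuous at $0$, and $\widehat b(0)=M$. Hence $E(t)\simeq t^{-\frac d2}$ and
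$$\Big\|\theta(t)-M(4\pi\gamma t)^{-\frac d2}e^{-\frac{|x|^2}{4\gamma t}}\Big\|_{L^2}=o(t^{-\frac d4}).$$
Since $\|\nabla\theta\|_{L^2}^2\simeq t^{-\frac d2-1}$, it follows from \eqref{darcy} that the rate of the kinetic energy in \eqref{wave} is optimal too. If the density happens to be bounded, we get
$$\|\rho-1\|_{L^2}\lesssim t^{-\frac d4},\qquad\|m\|_{L^2}+\|\rho-1-\theta\|_{L^2}\lesssim t^{-\frac d4-\frac12}.$$
The rates for $\rho-1$ and $m$ are those known for small smooth solutions.
\end{rema}

\begin{rema}
Some control of the defect is natural. Indeed, $m=0$, any time independent $\rho\leq1$, and $R=(1-\rho^\gamma)I$ form a steady solution of \eqref{ER}. Theorem \ref{th3} does not assert that $\kappa=0$ can be reached. We also do not treat different densities in different directions at infinity, which are allowed in \cite{ES,HP}.
\end{rema}

Section 2 collects notation and auxiliary lemmas. Section 3 contains the splitting estimate and the proof of Theorem \ref{th1}. Theorems \ref{th2} and \ref{th3} are proved in Sections 4 and 5.

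\section{Preliminaries}

We write $f\lesssim g$ for $f\leq Cg$, and $f\simeq g$ if both $f\lesssim g$ and $g\lesssim f$. The Fourier transform is $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, and $\|\cdot\|_{\mathcal M}$ is the total variation norm. For $f\in L^2$ and $\sigma>0$, summing the dyadic blocks gives
$$\|f\|_{\dot B^{-\sigma}_{2,\infty}}\simeq\sup_{r>0}r^{-\sigma}\|S_rf\|_{L^2}.$$
We set $q(s)=\min\{s^2,|s|\}$. Then $q(s+s')\lesssim q(s)+q(s')$ and $|s|\leq q(s)^{\frac12}+q(s)$.

The first lemma follows directly from the definition of $G$ and from $H''(\rho)=\gamma\rho^{\gamma-2}$.

\begin{lemm}\label{lemG}
Let $\rho\geq0$ and $r,r'\in[\frac12,2]$. Then
$$G(\rho|r)=r^\gamma G(\rho/r),\qquad p(\rho)-p(r)-p'(r)(\rho-r)=(\gamma-1)G(\rho|r).$$
If $\rho\leq4$, then $G(\rho|r)\simeq(\rho-r)^2$. If $\rho\geq4$, then $G(\rho|r)\simeq H(\rho)$. In particular,
\begin{align}\label{Gq}
q(\rho-r)+q(p(\rho)-p(r))\lesssim G(\rho|r),\qquad G(\rho|r)\lesssim G(\rho|r')+(r-r')^2.
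\end{align}
The constants depend only on $\gamma$.
\end{lemm}

Let $\trho$ be a function with values in $[\frac12,2]$, and let $U=\int G(\rho|\trho)\,dx$. Splitting according to whether $|\rho-\trho|\leq1$, we obtain from \eqref{Gq} that
\begin{align}\label{dec}
\rho-\trho=f_1+f_2,\qquad\|f_1\|_{L^2}^2+\|f_2\|_{L^1}\lesssim U.
\end{align}
Consequently,
\begin{align}\label{pair}
\int|\varphi||\rho-\trho|\,dx\lesssim\|\varphi\|_{L^2}U^{\frac12}+\|\varphi\|_{L^\infty}U,\qquad\|S_r(\rho-\trho)\|_{L^2}^2\lesssim U+r^dU^2.
\end{align}
Moreover, $\|m\mathbf 1_{\{\rho\leq4\}}\|_{L^2}^2\leq4K$ and $\|m\mathbf 1_{\{\rho>4\}}\|_{L^1}\lesssim E$. Thus $n$, $p(\rho)-1$ and $m$ are bounded in $L^1+L^2$ in terms of the energy.

We denote by $W_2^2(f,g)$ the optimal quadratic transport cost between two densities of equal mass. The next lemma is due to Y. Brenier and R. McCann.

\begin{lemm}[\cite{Br,Mc}, see also {\cite[Theorems 2.12 and 4.8]{Vi}}]\label{lemB}
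Let $Q$ be a bounded open box in a Euclidean space, and let $g\in L^1(Q)$ be positive with $\int_Qg=|Q|$. There is a Lipschitz convex function $\Phi$ such that $\nabla\Phi$ pushes $g\,dz$ forward to the Lebesgue measure on $Q$, and
$$\int_Q|\nabla\Phi(z)-z|^2g\,dz=W_2^2(g,1),\qquad\det D^2\Phi=g\quad\text{a.e. in }Q.$$
Here $D^2\Phi$ is the density of the absolutely continuous part of the distributional Hessian.
\end{lemm}

\begin{lemm}\label{lemT}
Let $B\subset\R^d$ be a cube of side $\ell$, and let $g\geq0$ have mean $1$ on $B$. Then
$$W_2^2(g,1)\leq C_d\,\ell^2\int_Bq(g-1)\,dx.$$
\end{lemm}

\begin{proof}
Talagrand's inequality \cite{Ta} states that $W_2^2$ is at most twice the relative entropy when the reference measure is the standard Gaussian. The uniform probability on $B$ is the image of the Gaussian under a $C\ell$-Lipschitz bijection. Hence every $g'\geq0$ of mean $1$ satisfies
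$$W_2^2(g',1)\lesssim\ell^2\int_B(g'\ln g'-g'+1)\,dx\leq\ell^2\int_B(g'-1)^2dx.$$
Write $g-1=f_1+f_2$ with $f_2=(g-1)\mathbf 1_{\{g>2\}}$, and denote means over $B$ by a bar. Take $g'=g-f_2+\overline{f_2}=1+f_1-\overline{f_1}$. Moving only the mass $f_2$ gives $W_2^2(g,g')\leq d\ell^2\int_Bf_2$. The inequality above gives $W_2^2(g',1)\lesssim\ell^2\int_Bf_1^2$. We conclude by the triangle inequality, since $f_1^2+f_2=q(g-1)$.
\end{proof}

The last lemma describes the bounded frequencies. Let $\Gamma(t,\xi)$ solve
$$\Gamma_{tt}+\Gamma_t+\gamma|\xi|^2\Gamma=0,\qquad\Gamma(0,\xi)=0,\quad\Gamma_t(0,\xi)=1.$$
For $|\xi|\leq r_0$ we have
\begin{align}\label{lam}
\lambda_-\leq-\tfrac12,\qquad-2\gamma|\xi|^2\leq\lambda_+\leq-\gamma|\xi|^2,\qquad|\lambda_++\gamma|\xi|^2|\lesssim|\xi|^4.
\end{align}

\begin{lemm}\label{lemL}
For a dissipative solution, set $N=\frac{m\otimes m}{\rho}+(\gamma-1)G(\rho)I+R$. Then $\|N(t)\|_{\mathcal M}\lesssim\cE(t)$ for a.e. $t$, and
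\begin{align}\label{duh}
\widehat n(t)=e^{\lambda_+t}\,\widehat b+e(t)-\int_0^t\Gamma(t-s,\xi)\,\xi\otimes\xi:\widehat N(s)\,ds,
\end{align}
where the first term is zero for $|\xi|>r_0$. For every $\Lambda>0$ there are $C,c>0$, depending only on $\Lambda,d,\gamma,E(0)$, such that
\begin{align}\label{Gam}
\|e(t)\|_{L^2(|\xi|\leq\Lambda)}\leq Ce^{-ct},\qquad|\Gamma(t,\xi)|\leq Ce^{-c|\xi|^2t}\quad\text{for }|\xi|\leq\Lambda.
\end{align}
In particular, for $0<r\leq r_0$,
\begin{align}\label{low}
\|\widehat n(t)-e^{\lambda_+t}\widehat b\|_{L^2(|\xi|\leq r)}\lesssim e^{-ct}+r^{2+\frac d2}\int_0^t\cE(s)\,ds.
\end{align}
\end{lemm}

\begin{proof}
The bound on $N$ follows from Definition \ref{def}. By Lemma \ref{lemG}, the system \eqref{ER} reads
$$n_t+\dv m=0,\qquad m_t+\gamma\nabla n+m=-\dv N.$$
Since $n$ and $m$ are bounded in $L^1+L^2$, their Fourier transforms solve the corresponding ordinary differential equations in $L^2_{loc}$. Duhamel's formula gives the integral in \eqref{duh} and the free part $(\Gamma_t+\Gamma)\widehat{n_0}-i\Gamma\,\xi\cdot\widehat{m_0}$.

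For $|\xi|\leq r_0$ we have $\Gamma=\frac{e^{\lambda_+t}-e^{\lambda_-t}}{\lambda_+-\lambda_-}$ and $\lambda_++1=-\lambda_-$. So the free part is $e^{\lambda_+t}\widehat b+O(e^{-t/2})(|\widehat{n_0}|+|\widehat{m_0}|)$. On the compact set $r_0\leq|\xi|\leq\Lambda$ both characteristic roots have negative real part, so $\Gamma$ and $\Gamma_t$ decay exponentially, uniformly in $\xi$. This proves \eqref{Gam}. Finally, \eqref{low} follows from $|\widehat N|\lesssim\cE$.
\end{proof}

\section{The energy decay rate}

In this section $(\rho,m,R,\cE)$ is a dissipative solution, and $z=(t,x)$. The constants in Lemma \ref{key} and Proposition \ref{split} depend only on $d$ and $\gamma$.

Let $Q=I\times B\subset(0,\infty)\times\R^d$ be a cube of side $L$, and let $Q'$ be the concentric cube of side $L/2$. If $L/\ell$ is an integer, we divide $B$ into cubes of side $\ell$. We denote by $\Pi f$ the function obtained by averaging $f(t,\cdot)$ over each of them, at each fixed time.

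The next lemma is the main step. It bounds the potential energy below the scale $\ell$ by $\ell^2$ times the kinetic energy.

\begin{lemm}\label{key}
There is $\ep_1>0$ with the following property. Let $0<\ep\leq\ep_1$, $1\leq\ell\leq\ep L$, $L/\ell\in\mathbb N$ and $r\in[\frac12,2]$. If $\Pi G(\rho|r)\leq\ep$ on $Q$, then
\begin{align}\label{keyest}
\int_{Q'}G(\rho|r)\,dz\lesssim\ep\int_QG(\rho|r)\,dz+\frac{\ell^2}{\ep}\int_Q\Big(\frac{|m|^2}{\rho}+\tr R\Big)+\int_Q|\Pi(\rho-r)|^2dz.
\end{align}
\end{lemm}

\begin{proof}
Let $c_r=r^{\frac{\gamma-1}2}$. In the time variable $c_rt$, the triple $\big(\frac\rho r,\frac m{rc_r},\frac R{r^\gamma}\big)$ solves \eqref{ER} with friction coefficient $1/c_r$, and $Q$ becomes a box with time side $c_rL$. Since $c_r\simeq1$, this changes only the constants in the argument below. We therefore assume $r=1$. We abbreviate $p=p(\rho)$, $G=G(\rho)$ and
$$X=\int_QG\,dz,\qquad\cK=\int_Q\Big(\frac{|m|^2}\rho+\tr R\Big).$$

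\noindent\textbf{The transport map.}
Fix $\delta\in(0,1)$ such that $\delta^{1/\gamma}+(d+2)\delta\leq\frac12$, and put
$$\pi=\max\{p,\delta\},\qquad h=\Pi\pi,\qquad g=\frac\pi h.$$
By \eqref{Gq} we have $q(\pi-1)\lesssim G$. Therefore
\begin{align}\label{h1}
(h-1)^2\leq(\Pi|\pi-1|)^2\lesssim\Pi G+(\Pi G)^2\lesssim\Pi G\leq\ep.
\end{align}
For small $\ep_1$ it follows that $h\in[\frac12,2]$. Hence
\begin{align}\label{g}
g\geq\frac\delta2,\qquad\rho+p\lesssim g,\qquad\Pi g=1.
\end{align}
Next, $\pi-1-\gamma(\rho-1)=(\gamma-1)G+(\pi-p)=O(G)$, because $G\gtrsim1$ where $p<\delta$. Averaging this relation gives $|h-1|\lesssim|\Pi(\rho-1)|+\Pi G$, and so
\begin{align}\label{h2}
\int_Q(h-1)^2dz\lesssim\int_Q|\Pi(\rho-1)|^2dz+\ep X.
\end{align}

Let $\Phi$ be given by Lemma \ref{lemB} for the density $g$ on the space-time cube $Q$. Set
$$w(z)=\nabla_z\Phi(z)-z=(w^0,w')\in\R\times\R^d.$$
Then $|w|\lesssim L$. Since $\Pi g=1$, one way to transport $g$ to $1$ is to do so separately at each time and in each small cube. By Lemma \ref{lemT} and \eqref{h1},
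\begin{align}\label{cost}
\int_Qg|w|^2dz\lesssim\ell^2\int_Qq(g-1)\,dz\lesssim\ell^2\int_Q\big(q(\pi-1)+(h-1)^2\big)dz\lesssim\ell^2X.
\end{align}

\noindent\textbf{Testing the equations.}
Consider the symmetric matrices of size $d+1$
$$A_0=\begin{pmatrix}\rho&m^T\\ m&\frac{m\otimes m}\rho+pI\end{pmatrix},\qquad A=A_0+\begin{pmatrix}0&0\\0&R\end{pmatrix},\qquad A_1=\begin{pmatrix}\rho&m^T\\ m&pI\end{pmatrix}.$$
We have $A\geq A_0\geq0$ and $\det A_0=\rho p^d$. The system \eqref{ER} says that
$$\int A:\nabla_zV=\int m\cdot V'\,dz\qquad\text{for all }V=(V^0,V')\in C_c^\infty(Q;\R^{1+d}).$$
Choose $\chi\in C_c^\infty(Q)$ with $0\leq\chi\leq1$, $\chi=1$ on $Q'$, and $|\nabla_z^j\chi|\lesssim L^{-j}$ for $j=1,2$. Let $\Phi_k$ be standard mollifications of $\Phi$, and let $w_k=\nabla_z\Phi_k-z$. On the support of $\chi$ and for large $k$ we have $|w_k|\lesssim L$ and $D^2\Phi_k\geq0$. Moreover, $w_k\to w$ and $D^2\Phi_k\to D^2\Phi$ a.e. The choice $V=\chi w_k$ gives
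\begin{align}\label{test}
\int\chi A:D^2\Phi_k=\int\chi\tr A+\int\chi m\cdot w_k'\,dz-\int A\nabla_z\chi\cdot w_k.
\end{align}
Set $\nu=\frac1{d+1}$. By the arithmetic-geometric mean inequality,
$$A:D^2\Phi_k\geq A_0:D^2\Phi_k\geq(d+1)\big(\rho p^d\det D^2\Phi_k\big)^\nu.$$
Since $|\nabla_z\chi||w_k|\lesssim1$, the contribution of $A-A_1$ to the right-hand side of \eqref{test} is $O(\cK)$. We apply Fatou's lemma on the left and dominated convergence on the right. As $\det D^2\Phi=g$, we obtain
\begin{align}\label{t1}
\int\chi\big[(d+1)(\rho p^dg)^\nu-\rho-dp\big]dz\leq C\cK+\int\chi m\cdot w'\,dz-\int A_1\nabla_z\chi\cdot w\,dz.
\end{align}

This inequality still contains terms of first order in $\rho-1$. They are cancelled by the push-forward identity $\int_Q\chi(z+w)g\,dz=\int_Q\chi\,dz$. Indeed, Taylor's formula and \eqref{cost} give
\begin{align}\label{t2}
\int\chi(g-1)\,dz=-\int g\nabla_z\chi\cdot w\,dz+O\Big(\frac{\ell^2}{L^2}X\Big).
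\end{align}
Define
$$F=(d+1)(\rho p^dg)^\nu-\rho-dp-(g-1).$$
Subtracting \eqref{t2} from \eqref{t1}, we find
\begin{align}\label{t3}
\int\chi F\,dz\leq C\cK+C\ep^2X+\int\chi m\cdot w'\,dz-\int(A_1-gI)\nabla_z\chi\cdot w\,dz.
\end{align}

By \eqref{g} and \eqref{cost},
$$\Big|\int\chi m\cdot w'\,dz\Big|\leq\cK^{\frac12}\Big(\int_Q\rho|w|^2dz\Big)^{\frac12}\lesssim\ell\,\cK^{\frac12}X^{\frac12}\leq\ep X+\frac{\ell^2}\ep\cK.$$
For the last term of \eqref{t3} we use
$$\frac{|A_1-gI|^2}g\lesssim\frac{|m|^2}\rho+\frac{(\rho-g)^2+(p-g)^2}{g}\lesssim\frac{|m|^2}\rho+G+(h-1)^2.$$
The second inequality holds for $\rho\leq4$ because $g\geq\frac\delta2$ and $|\rho-g|+|p-g|\lesssim|\rho-1|+|h-1|$. It holds for $\rho\geq4$ because then $\rho\lesssim g\simeq p\lesssim G$. By the Cauchy--Schwarz inequality, \eqref{h1} and \eqref{cost}, the last term of \eqref{t3} is at most $C\frac\ell L(X+\cK)^{\frac12}X^{\frac12}$. Altogether,
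\begin{align}\label{t4}
\int\chi F\,dz\leq C\Big(\ep X+\frac{\ell^2}\ep\cK\Big).
\end{align}

\noindent\textbf{Coercivity of $F$.}
We claim that, if $\ep_1$ is small,
\begin{align}\label{coer}
F\geq cG-C(h-1)^2.
\end{align}
If $p<\delta$, then $g\leq2\delta$. Thus $F\geq1-\delta^{1/\gamma}-(d+2)\delta\geq\frac12$, while $G\leq G(0)=1$.

If $p\geq\delta$, then $g=p/h$. With $y=h^{-\nu}$ we can write
$$F=F_0+(d+1)(y-1)\,p\,(\rho^\nu-1)+p\big[(d+1)y-d-y^{d+1}\big],$$
where
$$F_0=(d+1)\,p\,(\rho^\nu-1)-(\rho-1).$$
The square bracket is $O((h-1)^2)$. Since $\gamma\geq1$, we have $(p-\rho)(\rho^\nu-1)\geq0$, and therefore
$$F_0\geq(d+1)\rho(\rho^\nu-1)-(\rho-1).$$
The right-hand side and its derivative vanish at $\rho=1$, and its second derivative is $(1+\nu)\rho^{\nu-1}>0$. Hence $F_0>0$ for $\rho\neq1$, and $F_0\gtrsim(\rho-1)^2$ for $\rho\leq4$. For $\rho\leq4$ this gives
$$F\geq c(\rho-1)^2-C|h-1||\rho-1|-C(h-1)^2,$$
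which implies \eqref{coer}. For $\rho\geq4$, the ratio $F_0/(p\rho^\nu)$ is continuous and positive, and it tends to $d+1$ at infinity. So $F\geq(c-C|h-1|)p\rho^\nu\gtrsim G$ by \eqref{h1}. This proves \eqref{coer}.

The estimate \eqref{keyest} follows from \eqref{t4}, \eqref{coer} and \eqref{h2}.
\end{proof}

Averaging over the position of the cube turns Lemma \ref{key} into a Fourier splitting estimate. We allow a slowly varying reference density, which will be needed in Section 4.

\begin{prop}\label{split}
There are $\ep_0\in(0,1)$ and $C_*\geq1$ with the following property. Let $0<\ep\leq\ep_0$, $1\leq\ell\leq\ep L$ and $L/\ell\in\mathbb N$. Let $I\subset(0,\infty)$ be an interval of length $L$, and let $I'$ be its middle half. Let $\trho:I\times\R^d\to[\frac12,2]$ be Lipschitz, set $U(t)=\int G(\rho|\trho)\,dx$, and assume that
\begin{align}\label{small}
\ell^{-d}\sup_IU+L^2\|\nabla_{t,x}\trho\|_{L^\infty(I\times\R^d)}^2\leq\ep.
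\end{align}
Then
\begin{align}\label{splitest}
\int_{I'}U\,dt\leq C_*\int_I\Big(\ep U+\frac{\ell^2}\ep(K+\fd)+\|S_{\frac1{\ep\ell}}(\rho-\trho)\|_{L^2}^2+L^2\|\nabla_{t,x}\trho\|_{L^2}^2\Big)dt.
\end{align}
\end{prop}

\begin{proof}
For $y\in\R^d$ let $Q_y=I\times(y+(0,L)^d)$, and let $r_y$ be the mean of $\trho$ on $Q_y$. By \eqref{Gq} and \eqref{small}, we have $\Pi G(\rho|r_y)\leq C_0\ep$ on $Q_y$ for some $C_0\geq1$. We apply Lemma \ref{key} with $C_0\ep$ in place of $\ep$. We then replace $r_y$ by $\trho$ in every term. By \eqref{Gq} and Poincar\'e's inequality, the error is at most
$$C\int_{Q_y}|\trho-r_y|^2dz\lesssim L^2\int_{Q_y}|\nabla_{t,x}\trho|^2dz.$$
Now we integrate in $y$ and divide by $L^d$. Let $\omega_\ell=\ell^{-d}\mathbf 1_{(-\ell/2,\ell/2)^d}$. Since the small cubes move with $y$,
$$L^{-d}\int_{\R^d}\int_{y+(0,L)^d}|\Pi f|^2dxdy=\|\omega_\ell*f\|_{L^2}^2.$$
Using also Definition \ref{def}(c), we obtain \eqref{splitest} with $\|\omega_\ell*(\rho-\trho)\|_{L^2}^2$ as the third term.

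Finally, $|\widehat{\omega_\ell}(\xi)|\lesssim\min\{1,(\ell|\xi|)^{-1}\}$ and $\|\omega_\ell\|_{L^2}=\ell^{-\frac d2}$. We use the decomposition \eqref{dec} in the region $|\xi|>\frac1{\ep\ell}$ and get
$$\|\omega_\ell*(\rho-\trho)\|_{L^2}^2\lesssim\|S_{\frac1{\ep\ell}}(\rho-\trho)\|_{L^2}^2+\ep^2U+\ell^{-d}U^2.$$
By \eqref{small}, the last two terms are at most $2\ep U$.
\end{proof}

We now let the splitting radius depend on time.

\begin{prop}\label{rec}
Assume \eqref{hyp}. There are $T_1,\Lambda_1,C,c>0$, depending only on $d,\gamma,\kappa,E(0)$, such that for all $T\geq T_1$,
\begin{align}\label{recest}
\cE(2T)\leq2^{-\frac d2-3}\cE(T)+C\Big(\|S_{\Lambda_1/\sqrt T}\,b\|_{L^2}^2+T^{-2-\frac d2}\Big(\int_0^{2T}\cE\,dt\Big)^2+e^{-cT}\Big).
\end{align}
\end{prop}

\begin{proof}
Let $\ep\leq\ep_0$. We apply Proposition \ref{split} with
$$\trho=1,\qquad I=(T,2T),\qquad L=T,\qquad\ell=\frac T{\lceil\sqrt T/\ep\rceil}\in\Big[\frac{\ep\sqrt T}2,\ep\sqrt T\Big].$$
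Since $U\leq E(0)$, its hypotheses hold when $T$ is large in terms of $\ep$ and $E(0)$. We may also assume $\ep T\geq1$. By \eqref{EI} and \eqref{hyp},
$$\int_IU\,dt\leq T\cE(T),\qquad\int_I(K+\fd)\,dt\leq\cE(T)+\kappa e^{-T}.$$
Since $\cE$ is nonincreasing and $\cE=U+\frac12K+\fd$, we get
$$\frac T2\cE(2T)\leq\int_{I'}\cE\,dt\leq C_*\ep T\cE(T)+(C_*+1)\ep T\big(\cE(T)+\kappa e^{-T}\big)+C_*T\sup_{t\in I}\|S_rn(t)\|_{L^2}^2,$$
where $r=2\ep^{-2}T^{-\frac12}$. Fix $\ep$ so that $2(2C_*+1)\ep\leq2^{-\frac d2-3}$, and put $\Lambda_1=2\ep^{-2}$. For large $T$ we have $r\leq r_0$, and \eqref{recest} follows from \eqref{low}.
\end{proof}

\noindent\textbf{The proof of Theorem \ref{th1}.}
Since $E\leq\cE$ everywhere, $\cE\leq E+\kappa e^{-t}$ a.e., and $\cE$ is monotone, the bound \eqref{rate} holds for $E$ if and only if it holds for $\cE$.

(1) We have $b\in L^2$ and $\cE\leq E(0)$. So the large parenthesis in \eqref{recest} tends to zero as $T\to\infty$. The limit of $\cE$ is thus at most $2^{-\frac d2-3}$ times itself, and it vanishes.

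(2) Suppose that the parenthesis in \eqref{recest} is $O(T^{-\beta})$ with $0<\beta\leq\frac d2+2$. Then $x_j=(2^jT_1)^\beta\cE(2^jT_1)$ satisfies $x_{j+1}\leq\frac12x_j+C$. By monotonicity, $\cE(t)\lesssim(1+t)^{-\beta}$.

Let $b\in\dot B^{-\sigma}_{2,\infty}$, so that the first term in the parenthesis is $O(T^{-\sigma})$. If $\cE\lesssim(1+t)^{-\alpha}$ with $0\leq\alpha<1$, the second term is $O(T^{-\frac d2-2\alpha})$. Hence
$$\cE(t)\lesssim(1+t)^{-\min\{\sigma,\frac d2+2\alpha\}}.$$
We start from $\alpha=0$, and we replace $\alpha=1$ by $\alpha=\frac34$ if that value occurs. After finitely many steps we reach either the exponent $\sigma$ or an exponent larger than $1$. In the second case $\cE$ is integrable and the second term is $O(T^{-2-\frac d2})$. One more step then gives \eqref{rate}. All constants have the stated dependence.

Conversely, assume \eqref{rate}. Take $r=t^{-\frac12}\leq r_0$. By \eqref{lam} we have $e^{\lambda_+t}\geq e^{-2\gamma}$ for $|\xi|\leq r$. Hence \eqref{low} and \eqref{pair} yield
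\begin{align}\label{conv}
\|S_{1/\sqrt t}\,b\|_{L^2}\lesssim E(t)^{\frac12}+e^{-ct}+t^{-1-\frac d4}\int_0^t\cE\,ds.
\end{align}
The last term is $O(t^{-\frac d4-\sigma})$ if $\sigma<1$, $O(t^{-1-\frac d4}\ln t)$ if $\sigma=1$, and $O(t^{-1-\frac d4})$ if $\sigma>1$. In all cases it is $O(t^{-\frac\sigma2})$. Thus $b\in\dot B^{-\sigma}_{2,\infty}$.

(3) If $\sigma<\frac d2+2$, the last term of \eqref{conv} is $o(t^{-\frac\sigma2})$. The left-hand side is at least $c\,t^{-\frac\sigma2}$ for large $t$, and the lower bound follows.
\hfill$\Box$

\section{The diffusion wave and Darcy's law}

In this section we work under the assumptions of Theorem \ref{th2}, and constants may depend on the data and on $\kappa$. Put $a=\frac d2+1$. We know that $\cE(t)\lesssim(1+t)^{-\frac d2}$. Since $b\in\dot B^{-\frac d2}_{2,\infty}$, a dyadic decomposition gives, for $j\geq0$ and $t\geq1$,
\begin{align}\label{heat}
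\|\nabla^j\theta(t)\|_{L^2}\lesssim t^{-\frac d4-\frac j2},\qquad\|\nabla^j\theta(t)\|_{L^\infty}\lesssim t^{-\frac d2-\frac j2}.
\end{align}
Choose $T_0\geq1$ such that $|\theta|\leq\frac12$ for $t\geq T_0$. For such $t$ let
$$\trho=1+\theta,\qquad U=\int G(\rho|\trho)\,dx,\qquad Z=\frac12K+U+\fd.$$
By \eqref{Gq} we have $Z(t)\lesssim t^{-\frac d2}$, and our aim is $Z(t)\lesssim t^{-a}$. The identity $G(\rho)=G(\rho|\trho)+G(\trho)+G'(\trho)(\rho-\trho)$ gives
\begin{align}\label{Z}
Z=\cE-\int\big[G(\trho)+G'(\trho)(\rho-\trho)\big]dx.
\end{align}

\begin{lemm}\label{mono}For $T_0\leq s\leq t$ we have
$$Z(t)+\frac12\int_s^tK\,dt'\leq Z(s)+C(t-s)s^{-a}.$$
\end{lemm}

\begin{proof}
The function $G'(\trho)$ and its first derivatives are bounded in $L^2\cap L^\infty$, while $n$ and $m$ are bounded in $L^1+L^2$. After a cut-off, $G'(\trho)$ may therefore be used as a test function in the continuity equation. This gives
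$$\frac d{dt}\int\big[G(\trho)+G'(\trho)(\rho-\trho)\big]dx=\int G''(\trho)\big[\theta_t(\rho-\trho)+m\cdot\nabla\theta\big]dx.$$
By \eqref{pair}, \eqref{heat} and $U\lesssim t^{-\frac d2}$, we have $\int|\theta_t||\rho-\trho|\,dx\lesssim t^{-a}$ and $\int\rho|\nabla\theta|^2dx\lesssim t^{-a}$. By Young's inequality, the right-hand side above is at most $\frac12K+Ct^{-a}$ in absolute value. The lemma follows from \eqref{EI} and \eqref{Z}.
\end{proof}

\begin{lemm}\label{mid}
For fixed $\Lambda\geq r_0$ and $t\geq2T_0$,
$$\|S_\Lambda(\rho-\trho)(t)\|_{L^2}^2\leq C_\Lambda\Big(t^{-a}+t^{-\frac d2}\sup_{[t/2,t]}Z\Big).$$
\end{lemm}

\begin{proof}
We use \eqref{duh}. By \eqref{lam},
$$\|(e^{\lambda_+t}-e^{-\gamma|\xi|^2t})\widehat b\|_{L^2}\lesssim t\,\big\||\xi|^4e^{-\gamma|\xi|^2t}\,\widehat b\big\|_{L^2}\lesssim t^{-\frac d4-1}.$$
The term $e(t)$ is exponentially small. For the integral, \eqref{Gam} gives
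\begin{align}\label{ker}
\big\||\xi|^2\Gamma(t-s,\xi)\big\|_{L^2(|\xi|\leq\Lambda)}\lesssim(1+t-s)^{-1-\frac d4}.
\end{align}
Since $\cE(s)\lesssim(1+s)^{-\frac12}$, the times $s<t/2$ contribute at most $Ct^{-1-\frac d4}t^{\frac12}=Ct^{-\frac a2}$.

For $s\in[t/2,t]$ write $N=(\gamma-1)G(\trho)I+N'$. By \eqref{heat},
$$\|\Delta G(\trho)\|_{L^2}\lesssim\|\theta\|_{L^\infty}\|\Delta\theta\|_{L^2}+\|\nabla\theta\|_{L^\infty}\|\nabla\theta\|_{L^2}\lesssim s^{-\frac{3d}4-1}.$$
As $\Gamma$ is bounded, this part of $N$ contributes at most $Ct^{-\frac{3d}4}\leq Ct^{-\frac a2}$. For the other part, \eqref{pair} and $Z\lesssim s^{-\frac d2}$ give
$$\|N'(s)\|_{\mathcal M}\lesssim K+\fd+U+\int|\theta||\rho-\trho|\,dx\lesssim s^{-\frac d4}Z(s)^{\frac12}.$$
The right-hand side of \eqref{ker} is integrable in $s$. So $N'$ contributes at most $Ct^{-\frac d4}\sup_{[t/2,t]}Z^{\frac12}$.
\end{proof}

\noindent\textbf{The proof of Theorem \ref{th2}.}
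If $n_0,m_0\in L^1$, then $\widehat b$ is bounded and $b\in\dot B^{-\frac d2}_{2,\infty}$.

We apply Proposition \ref{split} with the fixed parameters
$$\ep=\min\Big\{\ep_0,\frac1{4C_*}\Big\},\qquad\ell=1,\qquad L=\lceil1/\ep\rceil,$$
on $I=(t,t+L)$. Condition \eqref{small} holds for large $t$. By Lemma \ref{mono},
$$\frac L2Z(t+L)\leq\int_{I'}Z\,ds+Ct^{-a},\qquad\int_IU\,ds\leq LZ(t)+Ct^{-a},$$
and
$$\int_IK\,ds\leq2\big(Z(t)-Z(t+L)\big)+Ct^{-a}.$$
Let $C_1=2(C_*\ep^{-1}+1)$. Combining these inequalities with \eqref{splitest}, \eqref{hyp}, \eqref{heat} and Lemma \ref{mid}, we find
$$\frac L2Z(t+L)\leq\frac L4Z(t)+C_1\big(Z(t)-Z(t+L)\big)+Ct^{-a}+Ct^{-\frac d2}\sup_{[t/2,t+L]}Z.$$
Hence, with $\vartheta=\frac{L/4+C_1}{L/2+C_1}<1$,
$$Z(t+L)\leq\vartheta Z(t)+Ct^{-a}+Ct^{-\frac d2}\sup_{[t/2,t+L]}Z.$$
Let $\mathcal Z(T)=\sup_{T_0\leq t\leq T}t^aZ(t)$, which is finite. There is $T_2$ such that, for $T_2\leq t\leq T-L$,
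$$(t+L)^aZ(t+L)\leq\Big(\vartheta\Big(1+\frac Lt\Big)^a+Ct^{-\frac d2}\Big)\mathcal Z(T)+C\leq\frac{1+\vartheta}2\mathcal Z(T)+C.$$
Thus $\mathcal Z(T)\leq\mathcal Z(T_2+L)+\frac{1+\vartheta}2\mathcal Z(T)+C$. So $\mathcal Z$ is bounded, and this proves \eqref{wave}.

It remains to prove \eqref{darcy}. From $Z\lesssim t^{-a}$, \eqref{Z}, \eqref{pair}, \eqref{heat} and $G(1+\theta)=\frac\gamma2\theta^2+O(|\theta|^3)$, we obtain
\begin{align*}
\cE&=\frac\gamma2\|\theta\|_{L^2}^2+O(t^{-\frac{d+1}2}),&\int n\theta\,dx&=\|\theta\|_{L^2}^2+O(t^{-\frac{d+1}2}),\\
\int\rho|\nabla\theta|^2dx&=\|\nabla\theta\|_{L^2}^2+O(t^{-\frac{d+3}2}),&\int n\theta_t\,dx&=\int\theta\theta_t\,dx+O(t^{-\frac{d+3}2}).
\end{align*}
Set
$$Y=\gamma^2\int_t^{2t}\|\nabla\theta\|_{L^2}^2ds=\frac\gamma2\big(\|\theta(t)\|_{L^2}^2-\|\theta(2t)\|_{L^2}^2\big).$$
The energy inequality gives $\int_t^{2t}K\,ds\leq Y+O(t^{-\frac{d+1}2})$. Testing the continuity equation with $\gamma\theta$ gives
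$$\gamma\int_t^{2t}\!\!\int m\cdot\nabla\theta\,dxds=\gamma\Big[\int n\theta\,dx\Big]_t^{2t}-\gamma\int_t^{2t}\!\!\int n\theta_t\,dxds=-Y+O(t^{-\frac{d+1}2}).$$
Expanding the square, we conclude that
$$\int_t^{2t}\!\!\int\frac{|m+\gamma\rho\nabla\theta|^2}\rho\,dxds\leq Y-2Y+Y+O(t^{-\frac{d+1}2}),$$
which is \eqref{darcy}.
\hfill$\Box$

\section{Solutions with a small defect}

The construction in this section uses standard tools. The compactness argument is that of \cite{BFH}. Restarting a solution in order to discard its defect is an idea from \cite{BFH,Fe}.

\begin{lemm}\label{exist}
For all data with $E(0)<\infty$ there is a dissipative solution of \eqref{eq}.
\end{lemm}

\begin{proof}
\textbf{Approximation.}
The energy density is convex in $(\rho,m)$ and vanishes at $(1,0)$. We replace the data by $(1,0)$ outside a large ball, take a convex combination with $(1,0)$, and mollify. None of these operations increases the energy. We obtain smooth data $(\rho_{0k},\rho_{0k}u_{0k})$ with $\rho_{0k}>0$ and with $\rho_{0k}-1$, $u_{0k}$ compactly supported. They converge to $(\rho_0,m_0)$ in $L^1_{loc}$.

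We regard these data as functions on a torus $\mathbb T_k$ whose side tends to infinity. Let $P_k$ be the orthogonal projection onto the space $X_k$ of trigonometric vector fields with frequencies $|\xi|\leq\Lambda_k$. Choose $\Lambda_k\to\infty$ and $\eta_k\to0^+$ so that
$$\int_{\mathbb T_k}\rho_{0k}|P_ku_{0k}-u_{0k}|^2dx+\eta_k\|P_ku_{0k}\|_{L^2}^2\to0.$$
We look for $u_k(t)\in X_k$ and $\rho_k$ such that
$$\partial_t\rho_k+\dv(\rho_ku_k)=0,\qquad P_k\big[\partial_t((\rho_k+\eta_k)u_k)+\dv(\rho_ku_k\otimes u_k)+\nabla p(\rho_k)+\rho_ku_k\big]=0,$$
with initial value $(\rho_{0k},P_ku_{0k})$. Given $u_k$, the method of characteristics gives a smooth positive $\rho_k$. The map $u\mapsto P_k((\rho_k+\eta_k)u)$ is invertible on $X_k$, and its inverse has norm at most $\eta_k^{-1}$. A contraction argument in $C([0,\tau];X_k)$ gives a local solution. Testing with $u_k$, we get
$$\frac d{dt}\cE_k+\int_{\mathbb T_k}\rho_k|u_k|^2dx=0,\qquad\cE_k=\int_{\mathbb T_k}\Big(\frac12(\rho_k+\eta_k)|u_k|^2+G(\rho_k)\Big)dx.$$
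So $u_k$ stays bounded in the finite dimensional space $X_k$, and the solution is global. Also $\limsup_k\cE_k(0)\leq E(0)$.

\noindent\textbf{Passage to the limit.}
Let $m_k=\rho_ku_k$. The functions $\rho_k-1$, $p(\rho_k)-1$ and $m_k$ are bounded in $L^1+L^2$, the tensor $\rho_ku_k\otimes u_k$ is bounded in $L^1$, and $\eta_ku_k\to0$ in $L^2$. All this is uniform in time. For $\varphi\in C_c^\infty(\R^d)$, the norm of $P_k\varphi-\varphi$ in $W^{1,\infty}\cap H^1(\mathbb T_k)$ tends to zero. Hence $(\rho_k,m_k)$ satisfies the weak form of \eqref{eq} up to errors that vanish locally uniformly in time.

Since $G$ is superlinear and $|m_k|=\rho_k^{1/2}\cdot\rho_k^{1/2}|u_k|$, the functions $\rho_k$ and $m_k$ are locally equi-integrable, uniformly in time. We apply the Arzel\`a--Ascoli and Helly theorems. Along a subsequence and for every $t$, we get $(\rho_k,m_k)(t)\rightharpoonup(\rho,m)(t)$ in $L^1_{loc}$ and $\cE_k(t)\to\cE^*(t)$. The limit $(\rho,m)$ is weakly continuous. Put $\cE(t)=\cE^*(t+)$. The functionals $E$ and $K$ are convex and weakly lower semicontinuous, which gives Definition \ref{def}(b).

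Along a further subsequence, weakly-$*$ in the dual of $L^1(0,\infty;C_0(\R^d))$,
$$\frac{m_k\otimes m_k}{\rho_k}\rightharpoonup\frac{m\otimes m}\rho+R_1,\qquad G(\rho_k)\rightharpoonup G(\rho)+R_2.$$
By convexity, $R_1\geq0$ and $R_2\geq0$. Moreover, $\int_{\R^d}(\frac12\tr R_1+R_2)\leq\cE-E$ for a.e. $t$. Since $p(\rho)=1+\gamma(\rho-1)+(\gamma-1)G(\rho)$, properties (a) and (c) hold with $R=R_1+(\gamma-1)R_2I$.
\end{proof}

\noindent\textbf{The proof of Theorem \ref{th3}.}
For any dissipative solution, $\cE$ is nonincreasing and $E$ is lower semicontinuous in time. Therefore
\begin{align}\label{usc}
\limsup_{t\downarrow s}\fd(t)\leq\fd(s)\qquad\text{for all }s\geq0.
\end{align}
Set $\tau_0=0$. Given $\tau_j$ and the state $(\rho,m)(\tau_j)$, take a dissipative solution on $[\tau_j,\infty)$ with this initial state, as provided by Lemma \ref{exist}. Its defect vanishes at $\tau_j$. Define
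$$\tau_{j+1}=\inf\{t>\tau_j:\ \fd(t)>\kappa e^{-t}\}.$$
By \eqref{usc} we have $\tau_{j+1}>\tau_j$. If $\tau_{j+1}=\infty$, we stop. Otherwise \eqref{usc} gives $\fd(\tau_{j+1})\geq\kappa e^{-\tau_{j+1}}$. We keep the solution on $[\tau_j,\tau_{j+1})$ and restart from its state at $\tau_{j+1}$.

At each restart the total energy drops by at least $\kappa e^{-\tau_{j+1}}$. Hence $\kappa\sum_{j\geq1}e^{-\tau_j}\leq E(0)$. So either the process stops or $\tau_j\to\infty$. The pair $(\rho,m)$ is weakly continuous across each $\tau_j$, and $\cE$ jumps downward there. The pieces therefore form a dissipative solution on $[0,\infty)$, and it satisfies \eqref{hyp} by construction.
\hfill$\Box$

\phantomsection
\addcontentsline{toc}{section}{\refname}
\end{document}
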